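\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\qbin}[2]{\genfrac[]{0pt}{}{#1}{#2}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}

\title{Quantum $Q$-systems, Scattering\\ and Positive Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
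\maketitle

\begin{abstract}
We find the spectral decomposition of the quantum $Q$-system evolution attached to any finite root system, and more generally of the quantized factorization dynamics of any pair of words. The infinite product of quantum dilogarithms along the evolution converges strongly, and its limit identifies the system with free motion in a Weyl chamber. The main step is an energy estimate derived from total positivity. As applications, we obtain the Plancherel theorem for quantum Coxeter--Toda systems of all types. We also prove, for every simple Lie algebra, the conjecture of Frenkel and Ip that positive representations of split real quantum groups are closed under tensor products.
\end{abstract}

\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}

A subtraction-free recursion relation defines a dynamical system on positive real numbers. After quantization the variables become positive operators on a Hilbert space, and one time step becomes a unitary operator. Solving the system then means decomposing that operator. Conserved quantities predict the answer, but they do not show that the predicted states are complete.

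The $Q$-systems of Kirillov and Reshetikhin \cite{KR} are basic examples. For type $A_r$, Di Francesco and Kedem \cite{DFK} expressed the solutions and conserved quantities as partition functions, and related the transfer matrices to the totally positive parts of Coxeter double Bruhat cells. They asked how the link with total positivity and with Coxeter--Toda systems extends to other Lie algebras. At the classical level, Williams \cite{W} identified the simply laced and twisted $Q$-systems with the factorization dynamics of \cite{HKKR}. This dynamics is defined on all double Bruhat cells \cite{Re}.

The quantum counterpart of the totally positive part of a cluster variety is the Hilbert space of Fock and Goncharov \cite{FG09}. Two well-known problems concern the factorization dynamics on this space. The first is the completeness of the eigenfunctions of the relativistic Toda chain, whose study was begun by Kharchev, Lebedev and Semenov-Tian-Shansky \cite{KLS}. The second is the conjecture of Frenkel and Ip \cite{FI} on the positive representations $\cP_\lambda$ of a split real quantum group. It states that $\cP_\lambda\otimes\cP_\mu$ is a direct integral of positive representations.

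In rank one these problems were solved by Kashaev \cite{Ka} and by Ponsot and Teschner \cite{PT}. Schrader and Shapiro solved both in type $A$ \cite{SS2,SS3}. They reduce a Dehn twist to that of the Toda chain by explicit mutations, and prove completeness using integral formulas for Whittaker functions. To our knowledge, both problems have remained open for general $\g$.

In this paper we solve them in all types, without computing any eigenfunction. We regard the factorization dynamics as the motion of a particle which is repelled by the walls of a Weyl chamber, and prove that every state is eventually free (Theorem~\ref{main}). This diagonalizes the quantum Coxeter--Toda Hamiltonians (Theorem~\ref{toda}). Together with the cluster realization of quantum groups \cite{SS1,Ip,GS}, it gives
\[
\cP_\lambda\otimes\cP_\mu\;\simeq\;\int_{\h_+}^{\oplus}\cP_\nu\otimes L^2(\R^{N-r})\,d\nu
\]
for every simple Lie algebra of rank $r$ with $N$ positive roots, where $\h_+$ is the Weyl chamber (Theorem~\ref{tensor}). It also gives a Peter--Weyl decomposition (Theorem~\ref{pw}).

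Three ideas come from $N$-body scattering theory: the use of repulsivity \cite{La}, the comparison with subsystems \cite{DS}, and Graf's propagation observables \cite{Gr}. That theory relies on conservation of energy, whereas a periodically kicked particle can in general accelerate forever. Our main task is to exclude this. We do so by quantizing a piecewise quadratic energy, built from the eigenvalues of totally nonnegative group elements.

The plan is as follows. Section~\ref{sys} defines the dynamics and writes its conserved quantities as sums over paths. Section~\ref{trop} constructs the classical energy, and Section~\ref{energy} proves the quantum energy estimate. Completeness is proved in Section~\ref{scat}. Sections~\ref{sectoda} and~\ref{secpos} contain the applications.

\section{Quantum $Q$-systems on words}\label{sys}

\subsection{Notation}

Let $\h$ be a Euclidean space with a basis $(\alpha_i)_{i\in I}$ of simple roots of a finite crystallographic root system. We call the elements of $I$ \emph{colors}. Put $d_i=(\alpha_i,\alpha_i)/2$ and $\alpha_i^\vee=\alpha_i/d_i$. Let $\omega_i$ be the fundamental weights, $\rho=\sum\omega_i$, and $\h_+$ the open dominant chamber. Fix $b>0$ and put $q=e^{\ii\pi b^2}$, $q_i=q^{d_i}$.

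Let $\cH$ be the $L^2$ space of a Euclidean space, with phase space $Z$. An \emph{observable} is a real affine function on $Z$. We identify it with the corresponding self-adjoint operator, so that $[A,B]=\{A,B\}/2\pi\ii$. The signs $\lesssim$ and $\asymp$ denote inequalities up to constant factors, and $y_+=\max(y,0)$.

\subsection{The quantum dilogarithm}

For $d>0$, Faddeev's quantum dilogarithm is
\begin{equation}\label{dilog}
\Phi(y)=\exp\int_{\R+\ii0}\frac{e^{-2\ii yw}}{4\sinh(bdw)\sinh(w/b)}\,\frac{dw}{w}.
\end{equation}
We recall its standard properties \cite{FKV}. It is meromorphic, has no zeros or poles in $|\mathrm{Im}\,y|<\sqrt d$, has modulus one on $\R$, and tends to $1$ as $\mathrm{Re}\,y\to-\infty$. Moreover
\begin{equation}\label{funeq}
\Phi(y-\tfrac{\ii bd}2)=(1+e^{2\pi by})\,\Phi(y+\tfrac{\ii bd}2),\qquad
\Phi(y)\Phi(-y)=\Phi(0)^2e^{\ii\pi y^2/d}.
\end{equation}
Define the \emph{kick function} $k$ by $\Phi(y)=\exp\big(\frac{2\pi\ii}{d}\int_{-\infty}^yk\big)$, and put $a=\min(1,k)$.

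\begin{lemma}\label{kick}
We have $y_+<k(y)\le y_++C$, $\;k'\asymp a$, and $|k^{(j)}|\lesssim a$ for each $j\ge1$. Moreover
\[
k(y+t)\le e^{C|t|}k(y),\qquad |\Phi-1|\lesssim a,\qquad |t|\,a(y)\lesssim k(y+t)+k(y-t).
\]
\end{lemma}

\begin{proof}
Differentiating \eqref{dilog} shows that $k''$ is the convolution of two probability densities of the form $\frac c2\cosh^{-2}(cy)$. This gives the bounds on $k$, and $|k^{(j)}|\lesssim k''$ for $j\ge2$. Integrating from $-\infty$ gives $k''\lesssim k'\lesssim k$. The function $k''$ is log-concave, hence so is $k$. Therefore $k'\gtrsim k$ on $(-\infty,0]$, and $\int_{-\infty}^yk\lesssim k(y)$ there. The last inequality follows from $k(y+|t|)\ge|t|k'(y)$.
\end{proof}

\subsection{The evolution}

Let $u=(i_1,i_2,\dots)$ and $v=(j_1,j_2,\dots)$ be finite words, each containing every color. Introduce coordinates $p\in\h$ and $\xi_s,\eta_t\in\R$, one for each letter. Their nonzero brackets are
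\begin{equation}\label{br}
\begin{aligned}
\{(\mu,p),\xi_s\}&=\tfrac12(\mu,\alpha_{i_s}),&
\{\xi_s,\xi_{s'}\}&=\tfrac12\sgn(s-s')\,(\alpha_{i_s},\alpha_{i_{s'}}),\\
\{(\mu,p),\eta_t\}&=\tfrac12(\mu,\alpha_{j_t}),&
\{\eta_t,\eta_{t'}\}&=-\tfrac12\sgn(t-t')\,(\alpha_{j_t},\alpha_{j_{t'}}).
\end{aligned}
\end{equation}
When $i_s=j_t=i$, put $y_{st}=\xi_s+\eta_t$ and give it the color $i$. Fix a \emph{realization}, that is, a bracket-preserving linear map from the span of the $(\mu,p)$ and the $y_{st}$ to the observables on some $\cH$.

Start from the word $e_{i_1}e_{i_2}\cdots f_{j_1}f_{j_2}\cdots$. Move the last letter $e$ to the right of all the letters $f$, then the preceding letter $e$, and so on. Number the exchanges of two letters of equal color by $m=1,\dots,M$. Let $\ell_m$ be the variable $y_{st}$ of the $m$th exchange, and $i(m)$ its color. Extend this to $m\in\Z$ by
\[
i(m+M)=i(m),\qquad \ell_{m+M}=\ell_m\circ\tau=\ell_m-(\alpha_{i(m)},p).
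\]
Here $\tau$ is the \emph{free step}, which fixes $p$. Write $\Phi_m=\Phi(\ell_m)$ and $k_m=k(\ell_m)$, with $d=d_{i(m)}$. These operators preserve the Schwartz space, and
\begin{equation}\label{heis}
\Phi_m^{-1}\,p\,\Phi_m=p+\alpha_{i(m)}^\vee k_m .
\end{equation}
The operator $U_0=e^{\ii\pi|p|^2}$ satisfies $U_0^{-1}\ell_mU_0=\ell_{m+M}$. We define the \emph{evolution operator} $U$ by
\begin{equation}\label{evol}
\Omega_m=\Phi_m\cdots\Phi_2\Phi_1,\qquad U=U_0\Omega_M,\qquad\text{so that}\quad U^n=U_0^n\,\Omega_{nM}.
\end{equation}

\begin{example}\label{cox}
Take $u=v=(1,\dots,r)$. The variables $y_i=y_{ii}$ commute, and we may take $\cH=L^2(\h)$, $y_i=(\alpha_i,x)$, $p=\frac1{2\pi\ii}\nabla_x$. The variables $y_i$ and $-y_i-(\alpha_i,p)$ form a seed with the exchange matrix $\left(\begin{smallmatrix}0&-C\\ C&0\end{smallmatrix}\right)$, up to sign conventions. Thus $U$ is one step of the quantum $Q$-system, of twisted type if the Cartan matrix $C$ is not symmetric \cite{W}.
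\end{example}

\subsection{Conserved quantities as sums over paths}

An \emph{exponential sum} is a finite linear combination of terms $e^{2\pi bF}$, with $F$ an observable and with coefficients that are combinations of powers of $q$. Two such sums $H,H'$ are \emph{related by the mutation at $\ell$}, of color $i$, if the substitution
\begin{equation}\label{mut}
e^{2\pi bF}\longmapsto\sum_{l\ge0}\qbin cl_{q_i}e^{2\pi b(F+l\ell)},\qquad c=\{F,\ell\}/d_i\in\Z,
\end{equation}
takes $H'$ to $H$, as a formal series.

Let $V$ be a Weyl module of $U_q(\g)$, with weight projectors $1_\mu$. Take the word obtained after the $m$th exchange, $0\le m\le M$. Replace its letters by divided powers $e_{i_s}^{(n_s)}$ and $f_{j_t}^{(n'_t)}$, and call the result $X_m(\mathbf n,\mathbf n')$. Define
\begin{equation}\label{ham}
H_m^V=\sum_{\mathbf n,\mathbf n',\mu}\Tr_V\big(X_m(\mathbf n,\mathbf n')1_\mu\big)\,
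\exp2\pi b\Big(\sum_sn_s\xi_s+\sum_tn_t'\eta_t+(\mu,p)\Big).
\end{equation}
This is a partition function of closed paths on the weight diagram of $V$. Since the paths are closed, each exponent $F$ is the sum of $(\mu,p)$ and of some variables $y_{st}$, with repetitions. The number of those of color $i$ is the \emph{$i$-charge} of $F$.

\begin{lemma}\label{cons}
The sums $H^V_{m-1}$ and $H^V_m$ are related by the mutation at $\ell_m$, and $H^V_M=H^V_0\circ\tau$.
\end{lemma}

\begin{proof}
Letters $e_i,f_j$ of different colors commute. On a vector of weight $\mu'$ we have \cite[3.1.9]{Lu93}
\[
e_i^{(n)}f_i^{(n')}=\sum_l\qbin cl_{q_i}f_i^{(n'-l)}e_i^{(n-l)},\qquad c=\tfrac12(\alpha_i^\vee,\mu'+\mu''),
\]
where $\mu''$ is the weight of the result. Let $\beta_L,\beta_R$ be the total weights of the letters to the left and right of the exchanged pair. Then $\mu'=\mu+\beta_R$ and $\mu''=\mu-\beta_L$, so \eqref{br} gives $c=\{F,\ell_m\}/d_i$. This is \eqref{mut}.

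Moving all the letters $e$ around the trace changes $\mu$ to $\mu+\beta$, where $\beta=\sum n_s\alpha_{i_s}$. The free step subtracts $(\beta,p)$ from the exponent. This proves the second claim.
\end{proof}

We therefore set $H^V_{m+M}=H^V_m\circ\tau$ for all $m$.

\begin{example}
In Example~\ref{cox} for $A_1$, the two-dimensional module gives
\[
H_0^V=e^{2\pi b(\omega,p)}+e^{2\pi b(y+(\omega,p))}+e^{-2\pi b(\omega,p)}.
\]
This quantizes the partition function $y_1+y_2+y_3$ of one hard particle in \cite[Section 3.2]{DFK}.
\end{example}

\section{Total positivity and the tropical energy}\label{trop}

In this section $z=(p,\xi,\eta)$ is a point with independent real coordinates. The functions we construct depend only on $p$ and the $y_{st}$, so they may afterwards be pulled back to $Z$.

\subsection{Tropical eigenvalues}

Let $v_m$ be the vector with $dA(v_m)=\{A,\ell_m\}/d_{i(m)}$ for all linear $A$. The \emph{tropical kick} is
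\[
T_m(z)=z+\ell_m(z)_+\,v_m .
\]
It is bi-Lipschitz, and preserves both $\ell_m$ and Lebesgue measure.

Put $q=1$ in the coefficients of \eqref{ham}, and drop the factor $2\pi b$. The result is $\Tr_Vg_m(z)$. Here $g_m(z)$ is the product of the elements $\exp(e^{\xi_s}e_{i_s})$ and $\exp(e^{\eta_t}f_{j_t})$, in the order of the word, followed by the torus element $e^p$. Let $h_m^V$ be the maximum of the exponents which occur in this trace.

By Lemma~\ref{cons}, $\Tr_Vg_m(z+\log(1+e^{\ell_m(z)})v_m)=\Tr_Vg_{m-1}(z)$. Replace $z$ by $Rz$, with $z$ generic, and let $R\to\infty$. By continuity we obtain, at every point,
\begin{equation}\label{tropcons}
h_m^V\circ T_m=h^V_{m-1},\qquad h^V_{m+M}=h_m^V\circ\tau .
\end{equation}

For $J\subset I$, deleting the letters with colors outside $J$ gives an element $g_m^J(z)$ of the Levi subgroup $G_J$. Define $h_m^{V,J}$ in the same way, for any $G_J$-module $V$. If $V$ is a $\g$-module, this is the maximum of those exponents of $h_m^V$ whose charges vanish outside $J$.

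\begin{lemma}\label{eig}
There is a continuous piecewise linear map $z\mapsto\lambda_m^J(z)\in\h$ such that $\lambda_m^J-p$ lies in the span of $(\alpha_j)_{j\in J}$, $\;(\alpha_j,\lambda^J_m)\ge0$ for $j\in J$, and
\[
h_m^{V,J}=\max\{(\mu,\lambda_m^J):\ \mu\text{ a weight of }V\}.
\]
\end{lemma}

\begin{proof}
The element $g_m^J(z)$ is totally nonnegative, hence a limit of totally positive elements of $G_J$. By Lusztig's theorem \cite[5.6, 8.8]{Lu94}, the latter are conjugate to elements of the positive torus. So $g_m^J(z)$ has the same characters as some $e^{\Lambda(z)}$, where $\Lambda(z)\in\h$ is $J$-dominant and $\Lambda(z)-p$ lies in the stated span. Thus
\[
\log\Tr_Vg^J_m(z)=\max_\mu\,(\mu,\Lambda(z))+O(1).
\]
For generic $z$, it follows that $\Lambda(Rz)/R$ converges. The pairing of the limit with $\omega_i$ is $h_m^{V,J}(z)$, for $V$ the simple $G_J$-module of highest weight $\omega_i$. This formula defines $\lambda_m^J$ everywhere, and the claims extend by continuity.
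\end{proof}

\subsection{The energy}

Define the \emph{energy} and its \emph{potential part} by
\[
E_m=|\lambda_m^I|^2,\qquad \Pi_m=E_m-|p|^2 .
\]
By \eqref{tropcons}, $E_m\circ T_m=E_{m-1}$ and $E_M=E_0\circ\tau$. The next result says that the gradient of $\Pi_m$ is controlled by the kicks at nearby times, however large the momentum is.

\begin{proposition}\label{pot}
We have $E_0\asymp|p|^2+\sum_{m=1}^M(\ell_m)_+^2$. There is an integer $L\ge 2M$ such that, for $0\le m\le M$,
\begin{equation}\label{lip}
|\Pi_m(z)-\Pi_m(z')|\lesssim|z-z'|\,\big(S(z)+S(z')\big),\qquad S=\sum_{|j|\le L}(\ell_j)_+ .
\end{equation}
\end{proposition}

\begin{proof}
For $V$ of highest weight $\omega_i$ we have $h_0^V=(\omega_i,\lambda_0^I)$. Its exponents include $(w\omega_i,p)$ for all Weyl group elements $w$, and $y_{st}+(\omega_i,p)$ for all $y_{st}$ of color $i$. Every exponent is at most $C(|p|+\sum(y_{st})_+)$. This gives the first claim.

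Fix a large integer $n$, and put $L=(n+2)M$. Given $z$, follow its orbit under $T_{m+1},\dots,T_{m+nM}$. Let $J$ be the set of colors of those steps $j$ at which $\ell_j\ge0$ on the orbit.

\emph{Step 1: near $z$ we have $E_m=|\lambda_m^J|^2$.} Let $i\notin J$, and let $h=h_m^V$ with $V$ fundamental. Let $w$ be a vector which raises the $y_{st}$ of color $i$ by $1$, and fixes $p$ and the other $y_{st}$. Let $w'$ be a vector which raises $(\alpha_i,p)$ by $1$, and fixes the other $(\alpha_j,p)$ and all $y_{st}$.

Small translations along $w$ and $w'$ commute with all the kicks on this orbit. The free step fixes $w$ and sends $w'$ to $w'-w$, as far as $p$ and the $y_{st}$ are concerned. Put $z^*=\tau^nT_{m+nM}\cdots T_{m+1}z$. Then \eqref{tropcons} gives
\[
h\big(z+\varepsilon(w'+nw)\big)=h(z^*+\varepsilon w')\qquad\text{for small }\varepsilon\ge0 .
\]
Let $C$ bound $|dF(w')|$ over all exponents $F$ of $h$. If $F$ attains the maximum at $z$ and has $i$-charge $c$, this identity gives $nc-C\le C$. Choosing $n>2C$ forces $c=0$.

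Hence $h_m^V=h_m^{V,J}$ near $z$, for all fundamental $V$. By Lemma~\ref{eig}, $\lambda^I_m$ and $\lambda_m^J$ are conjugate under the Weyl group there.

\emph{Step 2: for $j\in J$ we have $|(\alpha_j,p)|\lesssim S(z)$.} By induction along the orbit, each of its points is within $CS(z)$ of $z$. So $\ell_s(z)\ge-CS(z)$ for some step $s$ of color $j$. The claim follows from $\ell_s\mp(\alpha_j,p)=\ell_{s\pm M}\le S$.

\emph{Step 3.} Write $\delta=\lambda^J_m-p=\sum_{j\in J}\delta_j\alpha_j$. This map is Lipschitz. For $j\in J$, the function $(\omega_j,\delta)$ is a maximum of linear forms, one of which is $0$. Each of them is a sum of variables $y_{st}$ and of multiples of the $(\alpha_l,p)$ with $l\in J$. So $|\delta|\lesssim S$ at $z$, by Step~2. By Step~1,
\[
\Pi_m=|\delta|^2+2\sum_{j\in J}\delta_j\,(\alpha_j,p)
\]
near $z$. Thus $|\nabla\Pi_m|\lesssim S$ almost everywhere. Since $S$ is convex, \eqref{lip} follows.
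\end{proof}

\section{The quantum energy estimate}\label{energy}

\subsection{Coherent states}

Let $|z\ra$, $z\in Z$, be the Gaussian coherent states, with $\int|z\ra\la z|\,dz=1$. For a Schwartz vector $\psi$, put $\Psi(z)=\la z|\psi\ra$ and $d\mu_\psi=|\Psi|^2dz$. The law of an observable under $\mu_\psi$ is its law in the state $\psi$, convolved with a fixed centered Gaussian. By Lemma~\ref{kick},
\begin{equation}\label{hus}
\int k_j\,d\mu_\psi\asymp\la\psi,k_j\psi\ra .
\end{equation}

We need one elementary bound. Let $\ell$ be a linear observable, $P$ a polynomial in observables, and $g$ a function with $|g^{(j)}(t)|\le C_je^{C_j|t|}$ for all $j$. For every $R$,
\begin{equation}\label{coh}
|\la w|P\,g(\ell)|0\ra|\lesssim e^{-R|\ell(w)|}(1+|w|)^{-R},
\end{equation}
uniformly in $g$ for given $C_j$. Indeed, the vectors $e^{\pm R\ell}Pg(\ell)|0\ra$ are bounded in the Schwartz space. Also $e^{\mp R\ell}|w\ra$ is a coherent state at a bounded distance from $w$, multiplied by a number of size $e^{\mp R\ell(w)}$.

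\subsection{One kick}

\begin{lemma}\label{one}
Let $K$ be a finite sum of functions $k_j$ which includes $k_m$. Put $\psi'=\Phi_m\psi$ and $T=T_m$.
\begin{enumerate}\itemsep=0pt
\item[(a)] $\int K\,d\mu_{\psi'}\asymp\int K\,d\mu_\psi$.
\item[(b)] If $|f(z)-f(z')|\le|z-z'|(K(z)+K(z'))$, then $\big|\int f\,d\mu_{\psi'}-\int f\circ T\,d\mu_\psi\big|\lesssim\int K\,d\mu_\psi$.
\item[(c)] Suppose $K$ also includes $k_{m\pm M}$, and put $\Delta=|p|^2\circ T-|p|^2$. Then
\[
\Big|\,\|p\psi'\|^2-\|p\psi\|^2-\int\Delta\,d\mu_\psi\Big|\lesssim\int K\,d\mu_\psi .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $y=\ell_m(z)$, $y'=\ell_m(z')$, $\alpha=\alpha_{i(m)}$ and $G(z',z)=\la z'|\Phi_m|z\ra$. If $y\le0$, write $\Phi(y+t)=1+a(y)g(t)$. If $y>0$, write $\Phi(y+t)=e^{2\pi\ii yt/d}g(t)$; the first factor moves $|z\ra$ to $|Tz\ra$. In both cases Lemma~\ref{kick} shows that \eqref{coh} applies to $g$, uniformly in $y$. Hence
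\[
|G(z',z)|\lesssim e^{-c|z'-Tz|^2}+a(y)\,e^{-R|y'-y|}\,(1+|z'-Tz|)^{-R}.
\]

Both $K$ and $\log K$ are Lipschitz. Since $|Tz-z|\lesssim y_+$, we have $K\circ T\asymp K$. We also have $a(\ell_m)(1+K)\le2K$, and $a(y)e^{-R|y'-y|}\le\min(a(y),a(y'))$ for large $R$. These facts give, for every $R$,
\[
|G(z',z)|\,\big(K(z)+K(z')\big)\lesssim K(z)^{1/2}K(z')^{1/2}(1+|z'-Tz|)^{-R}.
\]
By the Schur test,
\begin{equation}\label{schur}
\iint(1+|z'-Tz|)\big(K(z)+K(z')\big)\,|\Psi'(z')\,G\,\Psi(z)|
\lesssim\Big(\int K\,d\mu_\psi\int K\,d\mu_{\psi'}\Big)^{1/2}.
\end{equation}
The two marginals of $\overline{\Psi'(z')}G(z',z)\Psi(z)\,dz'dz$ are $\mu_{\psi'}$ and $\mu_\psi$. Integrating $K(z)$ and $K(z')$ against this measure gives (a). Integrating $f(z')-f(Tz)$ gives (b).

For (c), put $B=\Phi_m^{-1}|p|^2\Phi_m-|p|^2$. By \eqref{heis},
\[
B=(\alpha^\vee,p)k_m+k_m(\alpha^\vee,p)+|\alpha^\vee|^2k_m^2,\qquad
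\Delta(z)=2(\alpha^\vee,p)y_++|\alpha^\vee|^2y_+^2 .
\]
The quantity to be bounded is $\iint\overline{\Psi(z')}\,\la z'|B-\Delta(z)|z\ra\,\Psi(z)$. Write $k(y+t)=y_++a(y)g(t)$. Again \eqref{coh} applies uniformly, and gives
\[
|\la z'|B-\Delta(z)|z\ra|\lesssim \gamma(z)\,e^{-R|y'-y|}(1+|z'-z|)^{-R},\qquad
\gamma=a(\ell_m)\big(1+|(\alpha,p)|+(\ell_m)_+\big).
\]
After lowering $R$, we may replace $\gamma(z)$ by $(\gamma(z)\gamma(z'))^{1/2}$. The last inequality of Lemma~\ref{kick} gives $\gamma\lesssim k_{m-M}+k_m+k_{m+M}$. The Schur test finishes the proof.
\end{proof}

\subsection{The total kick is finite}

For a Schwartz vector $\psi$, define $\psi_m$ for $m\in\Z$ by $\psi_0=\psi$ and $\psi_m=\Phi_m\psi_{m-1}$. Put
\[
\kappa_m=\la\psi_m,k_m\psi_m\ra=\la\psi_{m-1},k_m\psi_{m-1}\ra,\qquad
Q(\psi)=\|\psi\|^2+\|p\psi\|^2+\sum_{m=1}^M\|k_m\psi\|^2 .
\]

\begin{proposition}\label{est}
We have $\;\sup_{n\ge0}Q(U^n\psi)+\sum_{m\ge1}\kappa_m\lesssim Q(\psi)$.
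\end{proposition}

\begin{proof}
Assume $\|\psi\|=1$, and put $\cE_m(\varphi)=\|p\varphi\|^2+\int\Pi_m\,d\mu_\varphi$. By Proposition~\ref{pot}, $\cE_0+C\asymp Q$ on unit vectors, for a suitable $C$.

Let $K=\sum_{|j|\le L}k_j$, so that $K\ge S$. Conservation of $E_m$ says that $\Pi_m\circ T_m-\Pi_{m-1}=-\Delta$. So parts (b) and (c) of Lemma~\ref{one} give
\[
|\cE_m(\psi_m)-\cE_{m-1}(\psi_{m-1})|\lesssim\la\psi_{m-1},K\psi_{m-1}\ra,\qquad 1\le m\le M.
\]
The kernel of $U_0$ is bounded by $Ce^{-c|z'-\tau z|^2}$, and $\Pi_M=\Pi_0\circ\tau$. The proof of (b) therefore also gives
\[
|\cE_0(U\psi)-\cE_M(\psi_M)|\lesssim\la\psi_M,(K\circ\tau)\psi_M\ra .
\]
Apply (a) repeatedly, to the sums $k_j+k_l$. It shows that $\la\psi_m,k_j\psi_m\ra$ is bounded by a constant times the sum of the $\kappa_l$ with $l$ between $j$ and $m$. With $L'=L+M$, we obtain
\[
|\cE_0(U\psi)-\cE_0(\psi)|\lesssim\sum_{|j|\le L'}\kappa_j .
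\]
Replacing $\psi$ by $U\psi$ replaces $\kappa_j$ by $\kappa_{j+M}$. Summing over $n$ periods,
\begin{equation}\label{half}
Q(U^n\psi)\lesssim Q(\psi)+\sum_{j=-L'}^{nM+L'}\kappa_j .
\end{equation}

On the other hand, every kick increases $(\rho,p)$. By \eqref{heis},
\[
\sum_{j=1}^{nM}\kappa_j=\la U^n\psi,(\rho,p)U^n\psi\ra-\la\psi,(\rho,p)\psi\ra .
\]
By (a) and \eqref{hus}, $\sum_{|j|\le L'}\kappa_j\lesssim\sum_{|j|\le L'}\int k_j\,d\mu_\psi\lesssim Q(\psi)^{1/2}$, and similarly at the other end. Hence
\[
\sum_{j=-L'}^{nM+L'}\kappa_j\lesssim Q(\psi)^{1/2}+Q(U^n\psi)^{1/2}.
\]
Inserting this in \eqref{half} gives $Q(U^n\psi)\lesssim Q(\psi)$, and then the bound on $\sum\kappa_j$.
\end{proof}

\section{Asymptotic completeness}\label{scat}

Fix a Schwartz unit vector $\psi$ and put $\psi^n=\Omega_{nM}\psi$. Let $Y=(\ell_1,\dots,\ell_M)$. Define the injective map $A\colon\h\to\R^M$ by $(A\lambda)_s=(\alpha_{i(s)},\lambda)$, so that $\ell_{nM+s}=(Y-nAp)_s$.

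\subsection{The asymptotic momentum}

Let $F$ be an observable, $W=e^{2\pi\ii F}$ and $\sigma=\{F,\ell_m\}$. Then
\[
\Phi_m^{-1}W\Phi_m=e^{\pi\ii F}\,\frac{\Phi(\ell_m+\sigma/2)}{\Phi(\ell_m-\sigma/2)}\,e^{\pi\ii F}.
\]
By Lemma~\ref{kick},
\begin{equation}\label{weyl}
|\la\chi,(\Phi_m^{-1}W\Phi_m-W)\varphi\ra|\lesssim|\sigma|\,e^{C|\sigma|}\,\|k_m^{1/2}\chi\|\,\|k_m^{1/2}\varphi\| .
\end{equation}

\begin{lemma}\label{law}
The law of $p$ in the state $\psi^n$ converges to a probability measure $\nu$, carried by $\overline{\h_+}\setminus\{0\}$. For each $\zeta\in\R^M$, we have $e^{2\pi\ii\zeta\cdot Y/n}\psi^n-\psi^n\to0$.
\end{lemma}

\begin{proof}
The laws are tight by Proposition~\ref{est}. Their characteristic functions converge by \eqref{weyl}, since $\sum\kappa_m<\infty$.

For $F=\zeta\cdot Y/n$ and $m\le nM$ we have $\sigma=O(m/n)$. Since $\sum_{m\le nM}(m/n)\kappa_m\to0$ and $\la\psi,W\psi\ra\to1$, we get $\la\psi^n,W\psi^n\ra\to1$. This is the last claim.

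It follows that the law of $\ell_{nM+s}/n$ tends to that of $-(\alpha_{i(s)},\lambda)$ under $\nu$. By Lemma~\ref{one}(a), $\la\psi^n,k_{nM+s}\psi^n\ra\to0$. So $\nu$ is carried by $\overline{\h_+}$.

Since $\|\psi_m-\psi_{m-1}\|^2\lesssim\kappa_m$, we have $(U-U_0)U^n\psi\to0$. Therefore
\[
\la\psi,U^j\psi\ra=\lim_n\la U^n\psi,U_0^jU^n\psi\ra=\int e^{\ii\pi j|\lambda|^2}d\nu(\lambda).
\]
An atom of $\nu$ would thus produce an eigenvector of $U$. But $a(\ell_1)U^n\to0$ strongly, because this holds on Schwartz vectors. As $a(\ell_1)$ is injective, $U$ has no eigenvector.
\end{proof}

\subsection{Cutoffs on the scale of time}

Let $f(p,D)$ be a Schwartz function on $\h\times\R^M$, or a Schwartz function of $D$ alone. Denote by $f[t]$ its Weyl quantization at $D=Y/t$, defined by the Fourier integral. These operators are uniformly bounded. Write $X=D-Ap$, so that $X_s$ becomes $\ell_{nM+s}/n$ at $t=n$. We use three facts.

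\begin{enumerate}
\item[(F1)] $f[t]\,g[t]=(fg)[t]+O(1/t)$ in norm. This holds because all brackets between the components of $p$ and $Y/t$ are $O(1/t)$.

\item[(F2)] If $f$ is supported in $X_s\le-\delta<0$, then $f[n](\Phi_{nM+s}-1)$ and $(\Phi_{nM+s}-1)f[n]$ are $O(n^{-2})$. Indeed, let $\theta$ be smooth, equal to $0$ below $-\delta/2$ and to $1$ above $-\delta/4$. The products of $f[n]$ with $\theta(\ell_{nM+s}/n)$ are $O(n^{-\infty})$, since the symbols have disjoint supports \cite[Chapter 4]{Zw}. On the support of $1-\theta$, the function $\Phi-1$ is exponentially small in $n$.

\item[(F3)] Let $f$ be a finite sum of terms $g(X)P(D)e^{-c|D|^2}$, with $g\in C_c^\infty$ or $g=1$, and $P$ a polynomial. For $nM<m\le(n+1)M$,
\[
|\la\chi,(\Phi_m^{-1}f[n]\Phi_m-f[n])\varphi\ra|\lesssim\|k_m^{1/2}\chi\|\,\|k_m^{1/2}\varphi\|+n^{-2}\|\chi\|\,\|\varphi\| ,
\]
and the commutators of $f[n]$ with $k_m$ and $p$ are uniformly bounded. To see this, expand $f$ in the exponentials of $\zeta'\cdot X+\zeta\cdot D$. The weight decays rapidly in $\zeta'$ and like a Gaussian in $\zeta$, and $\sigma=O(|\zeta|+|\zeta'|/n)$. Use \eqref{weyl} for $|\zeta'|\le n$, and the trivial bound elsewhere. For the commutators, use that $k$ is Lipschitz.
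\end{enumerate}

\subsection{Removing one color}

Fix a color $i$, and let $\Omega'_m$ be the product $\Omega_m$ with the factors of color $i$ omitted. Up to renumbering, this is the product \eqref{evol} for the root system $I\setminus\{i\}$: one deletes the letters $i$ and projects $p$ to the span of the other roots. So Proposition~\ref{est} applies to it.

\begin{lemma}\label{ds}
Let $f\in C_c^\infty(\h)$ be supported in $(\alpha_i,\lambda)>0$. Then $(\Omega'_{nM})^{-1}f(p)\psi^n$ converges.
\end{lemma}

\begin{proof}
Choose $g\in C_c^\infty(\R^M)$ with $g(-A\lambda)=f(\lambda)$, supported where $X_s<0$ for all $s$ of color $i$. Following \cite{Gr}, put
\[
B=\big(g(X)-D\cdot\nabla g(X)\big)e^{-|D|^2}.
\]
By the last claim of Lemma~\ref{law}, $B[n]\psi^n-f(p)\psi^n\to0$. It suffices to prove that $u_n=(\Omega'_{nM})^{-1}B[n]\psi^n$ converges. We know that $\|u_n\|^2\to\int|f|^2d\nu$. So it is enough to show that
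\begin{equation}\label{goal}
\sup_{n\ge n_0}|\la u_{n_0},u_n-u_{n_0}\ra|\to0\qquad\text{as }n_0\to\infty .
\end{equation}

Put $\chi_m=\Omega_m'u_{n_0}$ and $\chi^n=\chi_{nM}$. Then $\chi^{n_0}=B[n_0]\psi^{n_0}$ and $\la u_{n_0},u_n\ra=\la\chi^n,B[n]\psi^n\ra$. By (F3) and Proposition~\ref{est}, $Q(U_0^{n_0}\chi^{n_0})$ is bounded independently of $n_0$. Apply Proposition~\ref{est} to the smaller system, starting at time $n_0$. It gives
\begin{equation}\label{chik}
\sum_{m>n_0M,\ i(m)\ne i}\|k_m^{1/2}\chi_m\|^2\le C .
\end{equation}

Next put $G=e^{-|D|^2/2}$ and $\Gamma_s=D_se^{-|D|^2/4}$. By (F1),
\[
\frac d{dt}G[t]=\frac1t\sum_s\Gamma_s[t]^*\Gamma_s[t]+O(t^{-2}).
\]
The numbers $\la\chi^n,G[n]\chi^n\ra$ are bounded. By (F3) and \eqref{chik}, the kicks change them by a bounded total amount. Therefore
\begin{equation}\label{graf}
\sum_s\int_{n_0}^\infty\|\Gamma_s[t]\chi^{\lceil t\rceil}\|^2\,\frac{dt}t\le C,\qquad
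\sum_s\int_1^\infty\|\Gamma_s[t]\psi^{\lceil t\rceil}\|^2\,\frac{dt}t<\infty,
\end{equation}
where the second bound is proved in the same way.

We now follow $\la\chi^n,B[n]\psi^n\ra$ over one period. First apply the kicks, with $B[n]$ fixed. A kick of color $i$ acts on $\psi$ only, and contributes $O(n^{-2})$ by (F2). Any other kick acts on both vectors, and contributes $O(\|k_m^{1/2}\chi_m\|\kappa_m^{1/2}+n^{-2})$ by (F3).

Then increase $t$ from $n$ to $n+1$. The symbol of $t\frac d{dt}B[t]$ is
\[
-D\cdot\partial_DB=\Big(D\cdot\nabla^2g(X)D+2|D|^2\big(g(X)-D\cdot\nabla g(X)\big)\Big)e^{-|D|^2}
=\sum_{s,s'}\Gamma_sB_{ss'}\Gamma_{s'},
\]
with Schwartz functions $B_{ss'}$. By (F1), the contribution is at most a constant times
\[
n^{-2}+\sum_{s,s'}\int_n^{n+1}\|\Gamma_s[t]\chi^{n+1}\|\,\|\Gamma_{s'}[t]\psi^{n+1}\|\,\frac{dt}t .
\]

Sum over $n\ge n_0$ and apply the Cauchy--Schwarz inequality. By \eqref{chik} and \eqref{graf}, the factors involving $\chi$ are bounded independently of $n_0$. Those involving $\psi$ are tails of a convergent series and of a convergent integral. This proves \eqref{goal}.
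\end{proof}

\subsection{The wave operator}

We arrive at the main result.

\begin{theorem}\label{main}
For every finite root system, all words $u,v$ containing every color, every realization and every $b>0$, the limit
\[
\cW=\lim_{m\to\infty}\Phi_m\cdots\Phi_2\Phi_1
\]
exists in the strong topology. It is an isometry of $\cH$ onto the spectral subspace $p\in\h_+$, and
\[
\cW\,U=e^{\ii\pi|p|^2}\,\cW .
\]
\end{theorem}

\begin{proof}
We prove convergence by induction on the number of colors, the empty case being trivial. It suffices to treat a Schwartz unit vector $\psi$. Let $\varepsilon>0$. By Lemma~\ref{law} there are $f_i\in C_c^\infty(\h)$, supported in $(\alpha_i,\lambda)>0$, with $\int|1-\sum_if_i|^2d\nu<\varepsilon^2$. For large $n$, the vector $\psi^n$ is then within $\varepsilon$ of $\sum_if_i(p)\psi^n$. Each term of this sum converges, by Lemma~\ref{ds} and the induction hypothesis. So $(\psi^n)$ is a Cauchy sequence. Since $\psi_m-\psi_{m-1}\to0$, the whole sequence $(\psi_m)$ converges.

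The intertwining relation follows from $\cW=\lim U_0^{-n}U^n$. No nonzero $(\mu,p)$ is a constant observable, by \eqref{br}, so $p$ has Lebesgue spectrum. By Lemma~\ref{law}, the range of $\cW$ lies in the stated subspace.

Conversely, let $\varphi$ be a Schwartz vector with $\varphi=f(p)\varphi$ for some $f\in C_c^\infty(\h_+)$. Such vectors are dense in that subspace. Choose $g\in C_c^\infty(\R^M)$ equal to $1$ near $0$, with support so small that all $X_s<0$ on the support of $F=f(p)g(D)$. Taylor expansion in the Fourier integral gives $F[n]\varphi=\varphi+O(n^{-2})$. By (F2), $\sum_m\|(\Phi_m-1)\varphi\|<\infty$. So $\Omega_m^{-1}\varphi$ converges to some $\psi$, and $\cW\psi=\varphi$.
\end{proof}

\section{Application to Coxeter--Toda systems}\label{sectoda}

\subsection{Mutations of unbounded operators}

Let $\cD$ be the space of vectors which lie in the domain of $e^F$ for every observable $F$. It is a core for each $e^F$, and exponential sums act on it. It is not preserved by $\Phi(\ell)$, because of the poles of $\Phi$. We avoid this difficulty by varying $b$.

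\begin{lemma}\label{cont}
Let $H$ and $H'$ be joined by a finite chain of exponential sums, in which consecutive terms are related by mutations. Let $\Omega$ be the product of the corresponding operators $\Phi(\ell)$, the first on the right. Then
\[
\la\varphi,\Omega H\psi\ra=\la H'^*\varphi,\Omega\psi\ra\qquad(\varphi,\psi\in\cD),
\]
where $H'^*$ is the formal adjoint. In particular, if $H=e^{2\pi bF}$ and $H'=e^{2\pi bF'}$, then $\Omega H\Omega^{-1}=H'$ as self-adjoint operators.
\end{lemma}

\begin{proof}
Keep the observables fixed. Both sides are real analytic in $b>0$. Indeed, for $b$ in a small complex neighborhood of a positive number, $\Phi(y)$ is holomorphic in $b$ and bounded uniformly in $y\in\R$. This follows from \eqref{dilog} for $y\le0$, and then from \eqref{funeq} for $y\ge0$. So we may assume that $b$ is small.

Let $\cD_\varepsilon$ be the common domain of the $e^F$ with $F$ linear of norm at most $\varepsilon$. We have $|\Phi(y+\ii t)|\le C_be^{2\pi|ty|/d}$ for $|t|\le\sqrt d/2$. Hence, for small $\varepsilon$, the operator $\Phi(\ell)$ maps $\cD_\varepsilon$ into $\cD_{c\varepsilon}$, with $c>0$ independent of $b$. On $\cD_\varepsilon$ we have $e^F\Phi(\ell)=\Phi(\ell+\{F,\ell\}/2\pi\ii)e^F$ for $|F|\le c\varepsilon$.

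For small $b$, these rules apply to every exponent in the finite chain. By \eqref{funeq}, conjugating a term with $c\ge0$ by $\Phi(\ell)^{-1}$ gives the finite sum \eqref{mut}. For $c\le0$, conjugating by $\Phi(\ell)$ gives the inverse substitution, which is also finite. Grouping the terms by the value of $c$ gives $\Omega H\psi=H'\Omega\psi$. The last claim follows because $\cD$ is a core for both monomials.
\end{proof}

\subsection{The Plancherel theorem}

In Example~\ref{cox}, the $H^V=H_0^V$ are the quantum Coxeter--Toda Hamiltonians, which are difference operators on $\h$. Their part of charge zero is the character
\[
\chi_V(p)=\sum_\mu\dim V_\mu\,e^{2\pi b(\mu,p)}.
\]

\begin{theorem}\label{toda}
For every simple Lie algebra and every $b>0$, the operator $\cW$ followed by the Fourier transform is a unitary map $\mathcal F\colon L^2(\h)\to L^2(\h_+)$. It takes $U$ to multiplication by $e^{\ii\pi|\lambda|^2}$, and
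\[
(\mathcal FH^V\psi)(\lambda)=\chi_V(\lambda)\,(\mathcal F\psi)(\lambda)\qquad\text{for all }V\text{ and all }\psi\in\cD .
\]
Thus the $H^V$ have commuting positive self-adjoint extensions, with simple joint Lebesgue spectrum parametrized by $\h_+$.
\end{theorem}

\begin{proof}
Only the displayed formula remains to be proved. Let $\varphi$ have Fourier transform in $C_c^\infty(\h_+)$, and let $O\subset\h_+$ be a compact neighborhood of its support. Let $\theta_n(x)$ be the convolution of the indicator function of $-nO$ with a fixed Gaussian probability density. Put $\varphi_n=\theta_n(x)U_0^n\varphi$. Then $\varphi_n\in\cD$, and
\[
e^{2\pi b(\beta,x)}e^{2\pi b(\mu,p)}\varphi_n=e^{2\pi b(\beta,x)}\,\theta_n(x-\ii b\mu)\,U_0^n\,e^{2\pi b(\mu,p)}\varphi .
\]
If $\beta$ is a nonzero sum of simple roots, the multiplier on the right is uniformly $O(e^{-cn})$. If $\beta=0$, it is bounded and tends to $1$ when $-x/n$ stays in a compact subset of the interior of $O$. In the state to which it is applied, $-x/n$ has the same limit law as $p$.

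So $\varphi_n-U_0^n\varphi\to0$ and $(H^V)^*\varphi_n-U_0^n\chi_V(p)\varphi\to0$. By Lemmas~\ref{cons} and~\ref{cont},
\[
\la\varphi_n,U^nH^V\psi\ra=\la(H^V)^*\varphi_n,U^n\psi\ra .
\]
In the limit, $\la\varphi,\cW H^V\psi\ra=\la\chi_V(p)\varphi,\cW\psi\ra$.
\end{proof}

\section{Application to positive representations}\label{secpos}

From now on $\g$ is simple, of rank $r$, with $N$ positive roots.

\subsection{The seed of a cyclic word}

A realized \emph{seed} is a family of observables $z_f$, indexed by the vertices of a quiver, with multipliers $d_f$. The mutation at $f$ replaces $z_f$ by $-z_f$, and each other $z_g$ by $z_g+(-\{z_g,z_f\}/d_f)_+z_f$. It acts on $\cH$ by $\Phi(z_f)$, and on Laurent polynomials by \eqref{mut}, as in \cite{FG09}. The opposite sign convention for brackets amounts to complex conjugation.

Repeat a word in the letters $e,f$ periodically. Give its letters the \emph{positions} $\xi_s$ and $-\eta_t$, adding $(\alpha_i,p)$ to a letter of color $i$ for each period to the right. A \emph{gap} is a pair of consecutive letters of one color. Its observable is the left position minus the right position. With the brackets \eqref{br}, the gaps form the standard seed of the cyclic word \cite{FG06}.

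The gaps of color $i$ have sum $-(\alpha_i,p)$, and each $y_{st}$ is a sum of consecutive gaps of the initial word. So a realization of this seed is a realization in the sense of Section~\ref{sys}. The $m$th exchange is the mutation at the gap $\ell_m$.

\subsection{The cluster realization of quantum groups}

We use the following known results. Items (a) and (b) are due to Goncharov and Shen \cite{GS}; see also \cite{FG06,SW} for the seeds of words. Item (c) is due to Schrader and Shapiro \cite{SS1} in type $A$ and to Ip \cite{Ip} in general; see also \cite{GS}.

\begin{enumerate}
\item[(a)] Triangulate a marked surface without self-folded triangles. Choose in each triangle an apex and a reduced word for $w_0$. This defines a seed, glued from the seeds of the triangles. All these seeds are related by mutations.

Suppose that some triangles form a ring, each having its base on the outer or inner circle and its apex on the other circle. The vertices inside the ring are the gaps of the cyclic word read from the triangles, with letters $e$ for outer bases and $f$ for inner bases. A flip moves the letters of one triangle through those of its neighbor. Each of the $r$ vertices on a base is joined to exactly two gaps. These are the gaps adjacent to one letter of its triangle, and the three vertices form an oriented $3$-cycle of simple arrows.

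\item[(b)] Each marked point $P$ on the boundary has generators $W_{P,i}$ and $K_{P,i}$, $i\in I$, which are Laurent polynomials in every seed. They are given by expressions which depend only on the triangles at $P$. These involve only vertices inside those triangles or on edges ending at $P$. The $K_{P,i}$ are monomials. If there are two triangles at $P$, then $W_{P,i}$ becomes a monomial after mutations inside them and on their common edge at $P$.

\item[(c)] Consider the once-punctured disc with two marked points $P,P'$, cut into two triangles with apex at the puncture. Its observables have a center of dimension $2r$, and a symplectic quotient of dimension $2N$. The center is spanned by the sums of the gaps of each color and by the logarithms of $K_{P,i}K_{P',i^*}$, where $\alpha_{i^*}=-w_0\alpha_i$. Take the irreducible realization in which these equal $-(\alpha_i,\lambda)$ and $0$. Then the generators at $P$ and $P'$ give the positive representation $\cP_\lambda$ on $L^2(\R^N)$; the $W$'s are the rescaled Chevalley generators. Gluing two such discs gives the twice-punctured disc, whose generators act on $\cP_\lambda\otimes\cP_\mu$ by the coproduct.
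\end{enumerate}

As usual, a generator is made into a positive self-adjoint operator by transporting it from a seed in which it is a monomial. By Lemma~\ref{cont}, the result is independent of choices, and all mutation operators intertwine these operators.

\subsection{Tensor products}

\begin{theorem}\label{tensor}
For every simple Lie algebra and all $\lambda,\mu\in\h$, there is a unitary equivalence
\[
\cP_\lambda\otimes\cP_\mu\;\simeq\;\int^\oplus_{\h_+}\cP_\nu\otimes L^2(\R^{N-r})\,d\nu
\]
which intertwines the self-adjoint generators. They act trivially on $L^2(\R^{N-r})$.
\end{theorem}

\begin{proof}
Cut the twice-punctured disc along an arc joining the punctures. The result is a ring with two outer and two inner sides. Triangulate it by four triangles, in the cyclic order $\mathsf E_1\mathsf E_2\mathsf F_1\mathsf F_2$. Here $\mathsf E_1,\mathsf E_2$ have outer bases, and are the only triangles at $P$. By (a) and (c), we may transport $\cP_\lambda\otimes\cP_\mu$ to this seed. It is a realization on $\cH=L^2(\R^{2N})$ in which each of $u,v$ is a concatenation of two reduced words for $w_0$.

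\emph{The limiting disc.} Consider the observables on the outer bases, together with the gaps of the cyclic word $u$ alone. These gaps are differences $\xi_s-\xi_{s'}$, with $(\alpha_i,p)$ subtracted for the gap which closes the cycle. They commute with $p$. If a base observable $\beta$ is attached to the letter $s$, the oriented $3$-cycle in (a) gives
\begin{equation}\label{base}
\{\beta,(\mu',p)\}=0\quad(\mu'\in\h),\qquad\{\beta,y_{s't}\}=d_{i_s}\delta_{ss'}\ge0 .
\end{equation}
These observables thus realize the seed of the once-punctured disc formed by $\mathsf E_1$ and $\mathsf E_2$. The gaps of color $i$ have sum $-(\alpha_i,p)$. Denote the generators of this disc by $W^0,K^0$.

\emph{The generators at $P$.} By \eqref{base}, the mutations at the $\ell_m$ never change the outer base observables. After a whole number of periods, $\mathsf E_1$ and $\mathsf E_2$ are again the only triangles at $P$. The gaps inside them and on their common edge are the same differences $\xi_s-\xi_{s'}$ as before. By (b),
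\[
\Omega_{nM}\,W_{P,i}\,\Omega_{nM}^{-1}=W^0_{P,i}\qquad(n\ge0),
\]
and likewise for $K_{P,i}$.

\emph{The generators at $P'$.} Let $M'$ be the number of exchanges which move the letters of $\mathsf E_2$. After $nM+M'$ mutations the cyclic order is $\mathsf E_1\mathsf F_1\mathsf F_2\mathsf E_2$. Now $\mathsf E_2$ and $\mathsf E_1$ are the only triangles at $P'$. Their common edge carries the gaps which close the cycle of $u$. So
\[
\Omega_{nM+M'}\,W_{P',i}\,\Omega_{nM+M'}^{-1}=W^0_{P',i}\qquad(n\ge0),
\]
and likewise for $K_{P',i}$.

\emph{The limit.} By Theorem~\ref{main}, both sequences of unitaries converge strongly to the same operator $\cW$. Pass to the limit in the one-parameter unitary groups of the generators. We find that $\cW$ identifies $\cP_\lambda\otimes\cP_\mu$ with the action of $W^0,K^0$ on the subspace $p\in\h_+$. In particular $K^0_{P,i}K^0_{P',i^*}=1$.

By the Stone--von Neumann theorem, we can write
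\[
\cH=L^2(\h)\otimes L^2(\R^N)\otimes L^2(\R^{N-r}).
\]
Here $p$ is multiplication by $\nu$ in the first factor, and a symplectic complement to the center of the limiting disc acts irreducibly in the second. By (c), the fiber over $\nu$ is $\cP_\nu\otimes L^2(\R^{N-r})$.
\end{proof}

The dual generators of the modular double are powers of these positive operators \cite{FI}, so they are intertwined as well.

\subsection{The regular representation}

Consider the annulus with two marked points on each boundary circle. Let $\mathcal R$ be the irreducible realization of its seed in which $K_{P,i}K_{P',i^*}=1$ on both circles. It carries two commuting actions of the quantum group, and is the cluster model of the regular representation.

\begin{theorem}\label{pw}
We have $\;\mathcal R\simeq\int_{\h_+}^\oplus\cP_\nu\boxtimes\cP_{-w_0\nu}\,d\nu$.
\end{theorem}

\begin{proof}
Use the same ring of four triangles. The previous proof applies to the outer generators. It applies to the inner ones after turning the annulus over, which exchanges the two kinds of triangles and replaces each color $i$ by $i^*$. This changes the order of two mutations $y_{st},y_{s't'}$ in a period only if $s<s'$ and $t<t'$, or conversely. Such mutations commute by \eqref{br}, so $\cW$ is the same in both cases.

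The observables of the two limiting discs commute with each other. Together with one $y_{st}$ of each color, they span all the observables of the seed. Hence $\mathcal R=L^2(\h)\otimes L^2(\R^N)\otimes L^2(\R^N)$, and the theorem follows from (c).
\end{proof}

\section{Conclusion}

We have shown that the quantized factorization dynamics is unitarily equivalent to free motion in a Weyl chamber, for all finite root systems and all pairs of words containing every color. The shortest words give the $Q$-system and the Plancherel theorem. The words $w_0w_0$ give the decompositions of tensor products and of the regular representation. In the proof of completeness, integrability and total positivity enter only through the classical estimate of Proposition~\ref{pot}.

Our transform is normalized by the outgoing free motion, and we have not computed its kernel. In type $A$ it agrees with the Whittaker transform of \cite{KLS,SS3} up to normalization, whenever the Hamiltonians are given the same self-adjoint extensions. It would be interesting to find explicit formulas in the other types.

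Theorems~\ref{tensor} and~\ref{pw} are instances of the rule for cutting a surface along a closed curve, which is predicted by the modular functor conjecture of \cite{FG09}. Theorem~\ref{main} applies to every curve which is the core of a ring of triangles. It does not directly cover a curve which cuts off a subsurface with no marked points or punctures, and we leave that case open.

\end{document}
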